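\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\NP}{\textbf{NP}}
\DeclareMathOperator{\lk}{lk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Embeddability in $\R^3$ as a fibered link exterior is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that no algorithm decides whether a triangulated $3$-manifold can be embedded in $\Sp^3$ as the exterior of a fibered link. This holds for manifolds with a fixed number of boundary tori that are known both to embed in $\R^3$ and to fiber over the circle. More precisely, when a fixed link is twisted $t$ times about an unknot, the set of $t$ for which the answer is positive can be any recursively enumerable set. We also show that it is undecidable whether a link exterior has an embedding in $\R^3$ in which given pairs of curves have linking number zero. Embeddability itself, by contrast, is \NP-hard but decidable. The reductions start from Hilbert's tenth problem, and they multiply integers by Dehn filling Hopf links.
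\end{abstract}

\section{Introduction}

Let $X$ be a compact connected $3$-manifold whose boundary is a nonempty union of tori. By a theorem of Fox~\cite{Fox}, $X$ embeds in $\R^3$ exactly when some Dehn filling of $X$ is $\Sp^3$, that is, when $X$ is the exterior of a link. Jaco and Sedgwick~\cite{JS} gave an algorithm for this problem when there is one boundary torus. Matou\v{s}ek, Sedgwick, Tancer and Wagner~\cite{MSTW} proved that embeddability in $\R^3$ is decidable for all $3$-manifolds and all simplicial complexes. De Mesmay, Rieck, Sedgwick and Tancer~\cite{dMRST} showed that the problem is \NP-hard already for torus boundary, and de Mesmay and Tancer~\cite{dMT} recently solved that case in doubly exponential time.

The hardness comes from the choice of fillings. A knot is determined by its exterior~\cite{GL}, but infinitely many links can share one. It is therefore natural to ask how complicated the family of all embeddings of $X$ can be, and whether it can be searched for a link of a given kind. A basic kind is that of \emph{fibered links}, the bindings of open book decompositions of $\Sp^3$. We consider the following problem.
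\begin{quote}
\textsc{Fibered Link Exterior}: given a triangulated $3$-manifold $X$, is $X$ homeomorphic to the exterior of a fibered link in $\Sp^3$?
\end{quote}

There are good reasons to expect an algorithm. Besides recognizing link exteriors, one can decide whether a given link is fibered~\cite{TW}, and deciding whether a $3$-manifold fibers over the circle is in \NP~\cite{Baroni}. In particular, the problem is decidable for one boundary torus. More broadly, the classical decision problems for orientable $3$-manifolds and their groups are solvable~\cite{AFW,Kuperberg}, while the familiar undecidability theorems for embeddings concern higher dimensions~\cite{MTW,MW}.

\paragraph*{Our results.}
We show that this expectation is wrong: the $\Sp^3$ fillings of a link exterior can carry out an arbitrary computation. If $L\cup\gamma$ is a link in which $\gamma$ is an unknot, let $L_t\subset\Sp^3$ be the image of $L$ under $1/t$ surgery on $\gamma$. Thus $L_t$ is obtained by giving $-t$ full twists to the strands of $L$ that pass through $\gamma$. We write $E(L)$ for the exterior of $L$.

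\begin{theorem}\label{T:main}
For every recursively enumerable set $S\subseteq\Z$ there is a link $L\cup\gamma\subset\Sp^3$, with $\gamma$ an unknot, such that the following hold for every $t\in\Z$.
\begin{enumerate}
\item $E(L_t)$ fibers over the circle.
\item $E(L_t)$ is homeomorphic to the exterior of a fibered link in $\Sp^3$ if and only if $t\in S$.
\end{enumerate}
\end{theorem}

For example, there is a single $3$-manifold whose $1/t$ filling on one boundary torus is a fibered link exterior exactly when $t$ is a prime. Taking $S$ to be nonrecursive gives the following statement, proved in Section~\ref{S:corollary}.

\begin{corollary}\label{C:main}
There is an integer $k$ such that \textsc{Fibered Link Exterior} is undecidable for manifolds that have $k$ boundary tori, embed in $\R^3$ and fiber over the circle. Moreover, when a link shares its exterior with a fibered link, the least crossing number of such a fibered link is not bounded by any computable function of the crossing number of the original link.
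\end{corollary}

A much simpler version of the construction shows that linking constraints are also enough to make embeddability undecidable.

\begin{theorem}\label{T:unlinked}
No algorithm decides, given a triangulated link exterior $X$ and a finite list of pairs of disjoint knots in $X$, whether $X$ has an embedding in $\R^3$ in which each listed pair has linking number zero.
\end{theorem}

These results leave open the conjecture that unconstrained recognition of link exteriors is in \NP~\cite{dMT}. Our manifolds contain essential tori, and we do not know whether Corollary~\ref{C:main} holds for hyperbolic manifolds. We have not tried to make $k$ small.

\paragraph*{Outline and techniques.}
We follow~\cite{dMRST} in encoding the unknowns by Dehn fillings of a link exterior and then excluding unintended embeddings. The unknowns there are Boolean. Ours are integers, namely the values of a cohomology class $\phi$ on certain curves; in the language of Eisenbud and Neumann~\cite{EN}, they are the multiplicities of a multilink. Presenting $X$ as a fibered link exterior requires an $\Sp^3$ filling together with a fibered class $\phi$ that takes the values $\pm1$ on the filling slopes. We use these requirements as follows.

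Local trefoils and a parity condition force all the relevant freedom in the filling onto a split union of unknots and Hopf links. On an unknot, the condition $\phi=\pm1$ expresses divisibility. This would not suffice, since the existential theory of addition and divisibility is decidable~\cite{Lipshitz}. On a Hopf link, the condition also involves a determinant, and the two together express multiplication. Fiberedness supplies the linear equations that connect these pieces. It is an open condition, but two copies of a two-bridge link exterior confine a ratio to an interval containing only one admissible value. Finally, a theorem of Lyon~\cite{Lyon} places the whole configuration on the pages of an open book, which ensures that the intended classes do fiber. The use of quadratic Diophantine equations to prove undecidability in topology has precedents in~\cite{CKMVW,MW}.

\section{Preliminaries}

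All $3$-manifolds are compact and oriented, embeddings are piecewise linear, and homology has integer coefficients unless stated otherwise. We pass to the smooth category when using differential forms. For background on links and surgery we refer to~\cite{Rolfsen}.

\subsection{Embeddings of link exteriors}

\paragraph{Slopes of an embedding.}
A component $\kappa$ of an oriented link $\Lambda\subset\Sp^3$ has a tubular neighborhood $N(\kappa)$, a meridian $\mu_\kappa$ and a longitude $\lambda_\kappa$. The meridians form a basis of $H_1(E(\Lambda))$, in which
\begin{equation}\label{E:longitude}
\lambda_\kappa=\sum_{\kappa'\neq\kappa}\lk(\kappa,\kappa')\,\mu_{\kappa'}.
\end{equation}
A \emph{slope} on a torus is a primitive homology class, taken up to sign.

If $R$ is either side of a torus $T\subset\Sp^3$, the Mayer--Vietoris sequence shows that $H_1(R)\cong\Z$ and that $H_1(T)\to H_1(R)$ is onto. Its kernel is generated by a slope, which we call the \emph{slope of $R$}. Gluing $R$ to a manifold along $T$ has the same effect on $H_1$ as Dehn filling along this slope.

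Now consider any embedding of $E(\Lambda)$ in $\Sp^3$. Each torus $\partial N(\kappa)$ bounds one complementary region, whose slope we denote by $r_\kappa$. Since $H_1(\Sp^3)=0$,
\begin{equation}\label{E:generate}
\text{the slopes $r_\kappa$ generate $H_1(E(\Lambda))$.}
\end{equation}

\begin{example}\label{X:split}
Filling the exterior of an unknot along $p\mu+q\lambda$ gives $\Sp^3$ if $p=\pm1$, and a manifold with nontrivial first homology otherwise.

The exterior of a Hopf link $\eta\cup\eta'$ with linking number $1$ is a thickened torus, in which $\mu_\eta=\lambda_{\eta'}$ and $\lambda_\eta=\mu_{\eta'}$. Filling it along
\[
p\mu_\eta+q\lambda_\eta\qquad\text{and}\qquad p'\lambda_{\eta'}+q'\mu_{\eta'}
\]
gives $\Sp^3$ if $pq'-qp'=\pm1$, and a manifold with nontrivial first homology otherwise. Filling the exterior of a split union gives the connected sum of the separate fillings.
\end{example}

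\paragraph{Local trefoils.}
To \emph{tie a local trefoil} in $\kappa$ is to take its connected sum with a trefoil inside a ball that meets the link in one unknotted arc of $\kappa$. If $\Lambda$ arises from $\Lambda'$ in this way, then
\begin{equation}\label{E:trefoil}
E(\Lambda)=E(\Lambda')\cup Q\cup E_J .
\end{equation}
Here $E_J$ is a trefoil exterior and $Q=\{\text{pair of pants}\}\times\Sp^1$. One boundary torus of $Q$ is glued to $E(\Lambda')$, one is glued to $E_J$, and the third is the new $\partial N(\kappa)$. On each of the three, the circle factor of $Q$ is the meridian.

\subsection{Fibered classes}

Let $X$ be a $3$-manifold whose boundary is a nonempty union of tori. A class $\phi\in H^1(X)$ is \emph{fibered} if it is induced by a bundle projection $X\to\Sp^1$; the fibers may be disconnected. Equivalently, $\phi$ is represented by a closed $1$-form that is nowhere zero and whose restriction to $\partial X$ is nowhere zero.

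A link is \emph{fibered} if, for some orientation, the class with value $1$ on every meridian is fibered. Hence $X$ is a fibered link exterior if and only if there are a fibered class $\phi$ and a slope on each boundary torus such that filling along these slopes gives $\Sp^3$ and $\phi$ is $\pm1$ on each of them.

\begin{lemma}\label{L:fibered}
Let $X$ be as above and let $\phi\in H^1(X)$.
\begin{enumerate}
\item[(a)] If $X$ is a trefoil exterior and $\phi\neq0$, or if $X=\{\text{pair of pants}\}\times\Sp^1$ and $\phi$ is nonzero on the circle factor, then $\phi$ is fibered.
\item[(b)] Cut $X$ along disjoint separating tori. If $\phi$ is fibered on every piece, then it is fibered on $X$.
\item[(c)] Cut $X$ along disjoint incompressible tori. If $\phi$ is fibered on $X$, then it is fibered on every piece.
\item[(d)] If $\phi$ is fibered and vanishes on a boundary slope, then it extends to a fibered class on the filling along that slope.
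\end{enumerate}
\end{lemma}

These facts are standard. Part (a) is immediate, part (b) holds because two fibrations of a torus in the same class are isotopic, and in (d) one caps off the fibers with meridian disks. Part (c) holds because the tori can be isotoped to be transverse to the fibration; see~\cite[Theorem~4.2]{EN} and~\cite{Thurston}.

\subsection{Diophantine equations}

By the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Matiyasevich}, every recursively enumerable set $S\subseteq\Z$ has the form $\{t:P(t,y)=0\text{ for some integer vector }y\}$, where $P$ is an integer polynomial. We use the following normal form. An \emph{affine form} is a function $c+\sum c_ix_i$ with integer coefficients.

\begin{lemma}\label{L:normal}
For every recursively enumerable $S\subseteq\Z$ there are finitely many affine forms $A_j,B_j,C_j$ in $x=(x_0,\dots,x_n)$ with the following properties, where $D(x)=x_1-x_0$.
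\begin{enumerate}
\item $t\in S$ if and only if some $x\in\Z^{n+1}$ satisfies $D(x)=t$ and $A_j(x)B_j(x)=C_j(x)$ for all $j$.
\item All coefficients of $A_j-5$, including the constant term, are divisible by $10$.
\item Adding the same integer to all coordinates of $x$ changes none of the forms.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1$ stand for $t$, and introduce variables for the coordinates of $y$ and for the intermediate products in the evaluation of $P$. The equation $P=0$ becomes a system of equations $A'B=C'$ in affine forms, a linear equation being the case $A'=0$. Replace each of them by the equivalent equation $(10A'+5)B=10C'+5B$. Finally, substitute $x_i-x_0$ for every $x_i$.
\end{proof}

\section{The reduction}\label{S:reduction}

\paragraph{Warm-up.}
We first prove Theorem~\ref{T:unlinked}, which shows how a quadratic equation arises from a Hopf link.

\begin{proof}[Proof of Theorem~\ref{T:unlinked}]
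Consider systems over $\Z$ that consist of the equations $y_i=z_i(z_i+1)$ for $1\le i\le n$, together with linear equations $\sum_i(b_iz_i+c_iy_i)=d$. Their solvability is undecidable, because
\[
2uv=(u+v)(u+v+1)-u(u+1)-v(v+1)
\]
allows them to express multiplication.

Let $X$ be the exterior of a split union of $n$ Hopf links $\eta_i\cup\eta_i'$ with linking number $1$, and let $e_i,e_i'$ be their meridians. Reflections preserve the vanishing of linking numbers, so we need only consider orientation-preserving embeddings $f\colon X\to\Sp^3$. For disjoint $1$-cycles $\sigma,\sigma'$ in $X$ put
\[
\Delta_f(\sigma,\sigma')=\lk(f\sigma,f\sigma')-\lk(\sigma,\sigma').
\]
Adding the boundary of a $2$-chain in $X$ to $\sigma$ changes both terms by the same intersection number. Thus $\Delta_f$ is a symmetric bilinear form on $H_1(X)$. Classes belonging to different Hopf links are orthogonal, since they have representatives separated by a sphere in $X$.

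Fix one Hopf link and drop the index. In the basis $e,e'$ write $r_\eta=(p,q)$ and $r_{\eta'}=(p',q')$. By~\eqref{E:generate} we may choose the signs so that $pq'-qp'=1$. For cycles $u$ on $\partial N(\eta)$ and $v$ on $\partial N(\eta')$, the number $\lk(fu,fv)$ vanishes when $u=r_\eta$ or $v=r_{\eta'}$. It therefore equals $c\det(r_\eta,u)\det(v,r_{\eta'})$ for some constant $c$. In the standard embedding it is the product of the $e'$-coordinate of $u$ and the $e$-coordinate of $v$. Hence $\Delta_f(e,e')=cqp'$ and $\Delta_f(e',e)=cpq'-1$, and symmetry gives $c=1$. We obtain
\[
\Delta_f(e,e)=-qq',\qquad \Delta_f(e,e')=qp',\qquad \Delta_f(e',e')=-pp'.
\]
If $\Delta_f(e,e)=1$ and $\Delta_f(e,e')=z$, it follows that $\Delta_f(e',e')=z(z+1)$. Conversely, every $z\in\Z$ occurs in this way: fill along $(p,q)=(-z-1,1)$ and $(p',q')=(z,-1)$. These fillings can be chosen independently for the $n$ Hopf links.

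The system is therefore solvable exactly when some $f$ satisfies $\Delta_f(e_i,e_i)=1$ for all $i$, and
\[
\Delta_f\Big(\sum_i(b_ie_i+c_ie_i'),\ \sum_ie_i'\Big)=d
\]
for each linear equation. To express a condition $\Delta_f(u,v)=d$, choose disjoint knots $\sigma,\sigma'\subset X$ in the classes $u,v$, and add clasps between them until $\lk(\sigma,\sigma')=-d$. The condition then reads $\lk(f\sigma,f\sigma')=0$. All these steps are effective.
\end{proof}

In the warm-up, the linear equations were imposed by curves given in the input. For Theorem~\ref{T:main} the manifold has to impose them by itself.

\paragraph{Full construction.}
Fix $S$ and the forms of Lemma~\ref{L:normal}. For a class $\phi$ on a link exterior we write
\[
m(\kappa)=\phi(\mu_\kappa),\qquad \ell(\kappa)=\phi(\lambda_\kappa).
\]
The numbers $m(\kappa)$ can be chosen freely, and they determine the numbers $\ell(\kappa)$ by~\eqref{E:longitude}. Each equation $A_jB_j=C_j$ will be represented by one unknot and one Hopf link, through the following lemma.

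\begin{lemma}\label{L:multiply}
Let $A,B,C$ be integers with $A\equiv5\pmod{10}$. Then $AB=C$ if and only if both of the following hold.
\begin{enumerate}
\item[(i)] There is an integer $s$ with $(4C+1)+4As=\pm1$.
\item[(ii)] There are integers $p,q,p',q'$ for which each of
\[
pq'-qp',\qquad p+4Bq,\qquad Ap'+(4C+2)q'
\]
belongs to $\{1,-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b=4(C-AB)+2$, and make the invertible substitution $P=p+4Bq$, $P'=p'+4Bq'$. The three expressions in (ii) become
\[
Pq'-qP',\qquad P,\qquad AP'+bq'.
\]
If $AB=C$, then $b=2$, and we take $s=-B$, $P=1$, $P'=-1$, $q=(1-A)/2$ and $q'=1-q$.

Conversely, assume (i) and (ii). Reduction modulo $4$ shows that the sign in (i) is positive. So $A$ divides $C$, and $b=4kA+2$ for an integer $k$. We must show that $k=0$.

After changing the signs of $P$ and $q$ if necessary, we have $P=1$, and thus $q'=qP'\pm1$. Substituting this in the third expression shows that $d=A+bq$ divides one of the odd numbers $b+1$ and $b-1$. Since $|A|\ge5$, the integer $A$ divides neither of them, so $q\ne0$. If $k\neq0$, then $|b|\ge4|A|-2>2|A|+1$, and hence
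\[
|d|\ge|b|-|A|>\tfrac12(|b|+1).
\]
A divisor this large must equal $\pm(b+1)$ or $\pm(b-1)$. Then $A\equiv d\equiv\pm1\pmod b$, which is impossible because $0<|A\mp1|<|b|$.
\end{proof}

\paragraph{The skeleton.}
We begin with an oriented link $\Lambda_0$ that has the following components.
\begin{itemize}
\item The \emph{flexible} components: an unknot $\gamma$ and, for each $j$, an unknot $\delta_j$ and a Hopf link $\eta_j\cup\eta_j'$ with linking number $1$. The sublink that they form is the split union of these unknots and Hopf links.
\item A \emph{unit} $\iota$ and \emph{variable} components $\xi_0,\dots,\xi_n$.
\item A \emph{test} component $\tau_\kappa$ for each flexible component $\kappa$.
\end{itemize}
To each flexible component we assign three affine forms. The first two are the intended values of $m(\kappa)$ and $\ell(\kappa)$.
\[
\begin{array}{c|c|c|l}
\kappa & M_\kappa & F_\kappa & \qquad G_\kappa\\ \hline
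\gamma & -2D & 2 & F_\kappa-64\\
\delta_j & 4C_j+1 & 4A_j & F_\kappa-64\\
\eta_j & 1 & 4B_j & F_\kappa-64-(4C_j+2)\\
\eta_j' & 4C_j+2 & A_j & F_\kappa-64-1
\end{array}
\]
Say that a component \emph{reads} the form $c+\sum c_ix_i$ if it has linking number $c$ with $\iota$ and $c_i$ with $\xi_i$. For every flexible $\kappa$ we require that
\[
\kappa\text{ reads }G_\kappa,\qquad \tau_\kappa\text{ reads }4-16M_\kappa,\qquad \lk(\kappa,\tau_\kappa)=16 .
\]
All linking numbers not yet specified are zero. Such a link exists: add split unknots to the flexible sublink, and band these unknots to the required numbers of meridians of the other components.

All coefficients of the forms $G_\kappa$ are even. Consequently, \emph{every linking number involving a nonflexible component is even}. By~\eqref{E:longitude}, a class with $m(\iota)=1$ and $m(\xi_i)=x_i$ satisfies
\begin{equation}\label{E:test}
\ell(\tau_\kappa)=4+16\big(m(\kappa)-M_\kappa(x)\big).
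\end{equation}
If in addition $m(\tau_\kappa)=4$ and $m(\kappa)=M_\kappa(x)$ for all flexible $\kappa$, then
\begin{equation}\label{E:intended}
\ell(\kappa)=F_\kappa(x)\qquad\text{for all flexible }\kappa .
\end{equation}

\paragraph{The binding.}
Next we add a nonflexible component $\beta$, supplied by the following variant of a theorem of Lyon.

\begin{lemma}\label{L:pages}
There is a fibered knot $\beta$ such that, after an isotopy of $\Lambda_0$, every component $\kappa$ of $\Lambda_0$ lies in the interior of a page of $\beta$, and this page induces the framing $\lambda_\kappa+3\mu_\kappa$.
\end{lemma}

\begin{proof}
Lyon~\cite{Lyon} proved that every link lies on the fiber surface of some torus knot; see also~\cite{AO}. Push the components onto distinct pages. It remains to show that we can change the framing of one component $\kappa$ by $+1$ or by $-1$.

Tie a trefoil in the binding, inside a small ball disjoint from $\Lambda_0$. The pages are unchanged outside the ball, and each now meets the ball in a fiber of the trefoil. In this part of the page containing $\kappa$, take the core of a Hopf band. It is an unknot with page framing $+1$ or $-1$, according to the handedness of the trefoil. Band $\kappa$ to it along an arc in the page that crosses the boundary of the ball once. This is a connected sum with a local unknot. It preserves the isotopy type of $\Lambda_0$ and changes only the framing of $\kappa$, by the desired amount.
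\end{proof}

Every component of $\Lambda_0$ misses some page, and so has linking number zero with $\beta$. Now tie a local trefoil in each nonflexible component of $\Lambda_0\cup\beta$, and call the resulting link $\Lambda$. We keep the names of the components. The parity condition and formulas~\eqref{E:test} and~\eqref{E:intended} hold for $\Lambda$, and the flexible sublink has not changed.

\paragraph{The free gadget.}
Let $\kappa$ be $\beta$ or a variable component, and put $h=\lambda_\kappa+3\mu_\kappa$. Inside $N(\kappa)$ take two copies $c_1,c_2$ of $\kappa$, parallel with respect to the framing $h$, and a small meridian circle $c_3$ of $c_1$. We replace $\kappa$ by $c_1\cup c_2\cup c_3$. This will allow $m(\kappa)$ to be any integer, even though $\phi$ must be $\pm1$ on the filling slopes.

\paragraph{The test gadget.}
This gadget uses two small links, whose construction we postpone to Section~\ref{S:sign}.

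\begin{proposition}\label{P:sign}
There are oriented links $W^+=\alpha^+\cup\rho^+$ and $W^-=\alpha^-\cup\rho^-$, each with two unknotted components and linking number $2$, with the following property. A class on $E(W^+)$ that is nonzero on both meridians is fibered exactly when these two values have the same sign. A class on $E(W^-)$ that is nonzero on both meridians is fibered exactly when they have opposite signs.
\end{proposition}

Let $\tau=\tau_\kappa$ be a test component. Identify $N(\tau)$ with the solid torus $E(\alpha^+)$ so that
\[
\lambda_{\alpha^+}=\mu_\tau,\qquad \mu_{\alpha^+}=\lambda_\tau .
\]
This solid torus contains $\rho^+$. Next, identify $N(\rho^+)$ with $E(\alpha^-)$ so that
\[
\lambda_{\alpha^-}=\mu_{\rho^+},\qquad \mu_{\alpha^-}=\lambda_{\rho^+}-8\mu_{\rho^+},
\]
where meridians and longitudes are those of the links $W^\pm$. Finally, tie a local trefoil in $\rho^-$. We replace $\tau$ by the resulting knot $\pi_\kappa\subset N(\tau)$, which has winding number $4$.

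The exterior of $\pi_\kappa$ in $N(\tau)$ is $E(W^+)\cup E(W^-)\cup Q\cup E_J$. If a class on it has $m(\tau)=m$ and $\ell(\tau)=\ell$, then~\eqref{E:longitude}, applied to $W^\pm$, gives
\begin{equation}\label{E:values}
\big(m(\alpha^+),m(\rho^+)\big)=\Big(\ell,\ \frac m2\Big),\qquad
\big(m(\alpha^-),m(\rho^-)\big)=\Big(2\ell-4m,\ \frac m4\Big),\qquad
m(\pi_\kappa)=\frac m4 .
\end{equation}

\paragraph{The link.}
Let $L\cup\gamma$ be the link obtained from $\Lambda$ by inserting all the free gadgets and test gadgets. The unit and the flexible components are left as they are. We have
\[
E(\Lambda)\subset E(L\cup\gamma)\subset E(L_t),
\]
where the last manifold is the filling of the middle one along $\mu_\gamma+t\lambda_\gamma$.

\section{$t\in S\Rightarrow E(L_t)$ is a fibered link exterior}\label{S:yes}

We start with the free gadget. Its fillings come from twisting along an annulus, a standard device that is used, for example, by Osoinach~\cite{Osoinach}.

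\begin{lemma}\label{L:free}
Let $Y$ be the exterior of $c_1\cup c_2\cup c_3$ in $N(\kappa)$, and let $\phi\in H^1(\partial N(\kappa))$ satisfy $\phi(h)\ne0$. Then $\phi$ extends to a fibered class on $Y$ with the following property. There are slopes on the three inner tori, each with $\phi$-value $\pm1$, such that filling along them gives a solid torus with meridian $\mu_\kappa$.
\end{lemma}

\begin{proof}
Let $\mu_i$ be the meridian of $c_i$, and let $h_1,h_2$ be the longitudes of $c_1,c_2$ given by the framing $h$. The classes $h,\mu_1,\mu_2,\mu_3$ form a basis of $H_1(Y)$. With a suitable orientation of $c_3$,
\[
\mu_\kappa=\mu_1+\mu_2,\qquad h_1=h+\mu_3,\qquad h_2=h .
\]
Write $m=\phi(\mu_\kappa)$ and $e=\phi(h)$. Choose $\varepsilon=\pm1$ with $\varepsilon+m(e+1)\neq0$, and extend $\phi$ by
\[
\phi(\mu_1)=\varepsilon+m(e+1),\qquad \phi(\mu_2)=-\varepsilon-me,\qquad \phi(\mu_3)=1 .
\]
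A torus around $c_1$ that also encloses $c_3$ cuts $Y$ into two copies of $\{\text{pair of pants}\}\times\Sp^1$, with circle factors $h$ and $\mu_1$. Since $\phi$ is nonzero on both, it is fibered by Lemma~\ref{L:fibered}(a,b).

The slopes $\mu_1-mh_1$, $\mu_2+mh_2$ and $\mu_3$ have $\phi$-values $\varepsilon$, $-\varepsilon$ and $1$. Filling along $\mu_3$ erases $c_3$. A power of the twist along the annulus between $c_1$ and $c_2$ then takes the other two slopes to $\mu_1$ and $\mu_2$, and is the identity on $\partial N(\kappa)$. So the filled manifold is a solid torus with meridian $\mu_\kappa$.
\end{proof}

\begin{proposition}\label{P:yes}
For every $t\in\Z$ the manifold $E(L_t)$ fibers over the circle. If $t\in S$, it is the exterior of a fibered link in $\Sp^3$.
\end{proposition}

\begin{proof}
Choose $x\in\Z^{n+1}$ with $D(x)=t$. If $t\in S$, choose it so that $A_j(x)B_j(x)=C_j(x)$ for all $j$. For a positive integer $K$, define a class $\phi$ on $E(\Lambda_0\cup\beta)$ by
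\[
m(\iota)=1,\quad m(\xi_i)=x_i,\quad m(\kappa)=M_\kappa(x),\quad m(\tau_\kappa)=4,\quad m(\beta)=K,
\]
where $\kappa$ runs over the flexible components. By~\eqref{E:test} and~\eqref{E:intended}, we have $\ell(\tau_\kappa)=4$ and $\ell(\kappa)=F_\kappa(x)$.

\smallskip\noindent\emph{The values on the page framings.}
We first arrange that $\ell+3m\neq0$ on every component of $\Lambda_0$. These numbers do not depend on $K$. They are odd for $\iota$, $\delta_j$, $\eta_j$ and $\eta_j'$. For $\gamma$ the value is $2-6t$, and for a test component it is $16$. It remains to consider the variable components. Adding the same integer to all the $x_i$ changes none of our affine forms. It does not change $\ell(\xi_i)$ either, because $\xi_i$ links only flexible and test components. After adding a large integer, we therefore have both $x_i\ne0$ and $\ell(\xi_i)+3x_i\ne0$ for all $i$.

\smallskip\noindent\emph{Fibering the skeleton.}
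We claim that $\phi$ is fibered for large $K$. This is the usual perturbation argument for nonsingular closed forms~\cite{Thurston}, with some care at the boundary. Write $\phi=\psi+K[d\theta]$, where $\theta\colon E(\beta)\to\R/\Z$ is the fibration and $\psi(\mu_\beta)=0$. For each component $\kappa$ of $\Lambda_0$, choose linear coordinates on $\partial N(\kappa)$ in which the straight circles of slope $\lambda_\kappa+3\mu_\kappa$ lie in pages. Represent $\psi$ by a closed form $\omega$ whose restriction to each of these tori has constant coefficients.

The form $d\theta$ is nowhere zero, and so is its restriction to $\partial N(\beta)$. By compactness, the same is true of $\omega+K\,d\theta$ for large $K$. Along the chosen circles on $\partial N(\kappa)$, the form $d\theta$ vanishes, whereas $\omega$ is nowhere zero because $\ell(\kappa)+3m(\kappa)\ne0$. Thus $\omega+K\,d\theta$ is also nowhere zero on these boundary tori, and the claim follows.

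\smallskip\noindent\emph{Fibering the gadgets.}
We have $m\neq0$ on every nonflexible component. By~\eqref{E:trefoil} and Lemma~\ref{L:fibered}(a,b), the class on $E(\Lambda)$ with the same values on meridians is fibered. Extend it over the free gadgets by Lemma~\ref{L:free}; for $\beta$, the hypothesis holds because $\ell(\beta)+3m(\beta)=3K$.

On a test component $m=\ell=4$. The class extends over the test gadget, and by~\eqref{E:values} its values on the meridians of $W^+$ and $W^-$ are $(4,2)$ and $(-8,1)$, while $m(\pi_\kappa)=1$. It is fibered on each piece, by Proposition~\ref{P:sign} and Lemma~\ref{L:fibered}(a). Hence we obtain a fibered class $\phi$ on $E(L\cup\gamma)$. Since
\[
\phi(\mu_\gamma+t\lambda_\gamma)=-2D(x)+2t=0,
\]
it extends to a fibered class on $E(L_t)$. This proves the first assertion.

\smallskip\noindent\emph{The filling.}
Suppose that $t\in S$. Fill $\iota$ and the knots $\pi_\kappa$ along their meridians, and fill the free gadgets as in Lemma~\ref{L:free}. This refills every nonflexible component of $\Lambda$ along its meridian, so only the flexible sublink remains.

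The component $\gamma$ is already filled along $\mu_\gamma+t\lambda_\gamma$. For each $j$, apply Lemma~\ref{L:multiply} to $A_j(x),B_j(x),C_j(x)$, and fill along
\[
\mu_{\delta_j}+s\lambda_{\delta_j},\qquad p\mu_{\eta_j}+q\lambda_{\eta_j},\qquad p'\lambda_{\eta_j'}+q'\mu_{\eta_j'} .
\]
The result is $\Sp^3$, by Example~\ref{X:split}. The values of $\phi$ on these three slopes are
\[
(4C_j(x)+1)+4A_j(x)s,\qquad p+4B_j(x)q,\qquad A_j(x)p'+(4C_j(x)+2)q',
\]
each of which is $\pm1$. The same holds on all other boundary tori of $E(L_t)$. Therefore $E(L_t)$ is a fibered link exterior.
\end{proof}

\section{$t\in S\Leftarrow E(L_t)$ is a fibered link exterior}\label{S:no}

For the converse we have to control every embedding of $E(L_t)$ in $\Sp^3$. This is the purpose of the trefoils and of the parity condition.

\begin{lemma}\label{L:rigid}
Let $\kappa$ be a component of a link $\Gamma$. Suppose that $\kappa$ has a local trefoil and has even linking number with every other component. Then $r_\kappa=\pm\mu_\kappa$ for every embedding of $E(\Gamma)$ in $\Sp^3$.
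\end{lemma}

\begin{proof}
Write $E(\Gamma)=E(\Gamma')\cup Q\cup E_J$ as in~\eqref{E:trefoil}, and let $\mu$ be the circle factor of $Q$. In the given embedding $Q$ has three complementary regions. They are $E_J$, a region $R$ with slope $r_\kappa$, and a region $R'\supseteq E(\Gamma')$, whose slope we denote by $r'$.

We first show that $r'\ne\pm\mu$. By~\eqref{E:longitude} and the parity assumption, the longitude on $\partial R'$ vanishes in $H_1(E(\Gamma');\Z/2)$, and hence in $H_1(R';\Z/2)$. The latter group is nonzero and is generated by this longitude and $\mu$. So $\mu$ is not null-homologous in $R'$.

Every torus in $\Sp^3$ bounds a solid torus, so $V=Q\cup R\cup R'$ is a solid torus. The only filling of $E_J$ that gives $\Sp^3$ is the meridional one~\cite{GL}. Therefore $\mu$ vanishes in
\[
H_1(V)=H_1(Q)/\langle r_\kappa,r'\rangle .
\]
Take the basis $\mu,\sigma,\sigma'$ of $H_1(Q)$, where $\sigma\subset\partial R$ and $\sigma'\subset\partial R'$ are boundary curves of the pair of pants. Write $r_\kappa=p\sigma+q\mu$ and $r'=p'\sigma'+q'\mu$. We have shown that $p'\neq0$ and that $\mu=ur_\kappa+u'r'$ for some integers $u,u'$. Comparing coefficients gives $u'=0$, then $u\ne0$, and finally $p=0$.
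\end{proof}

\begin{proposition}\label{P:no}
If $E(L_t)$ is homeomorphic to the exterior of a fibered link in $\Sp^3$, then $t\in S$.
\end{proposition}

For the rest of this section, fix an $\Sp^3$ filling of $E(L_t)$ and a fibered class $\phi$ that is $\pm1$ on all filling slopes. The filling gives embeddings of both $E(\Lambda)$ and $E(L\cup\gamma)$ in $\Sp^3$. On a torus that belongs to $\partial E(L_t)$, the slope of either embedding is the filling slope.

Lemma~\ref{L:rigid}, applied to $\Lambda$, gives
\begin{equation}\label{E:rigid}
r_\kappa=\pm\mu_\kappa\qquad\text{for every nonflexible component $\kappa$ of $\Lambda$.}
\end{equation}
In particular $m(\iota)=\pm1$. Replacing $\phi$ by $-\phi$ if necessary, we assume that $m(\iota)=1$. We put $x_i=m(\xi_i)$, and we will show that $x$ solves the system of Lemma~\ref{L:normal}.

\begin{claim}\label{C:tests}
For every flexible component $\kappa$ we have $m(\kappa)=M_\kappa(x)$ and $\ell(\kappa)=F_\kappa(x)$.
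\end{claim}

\begin{proof}
Write $\tau=\tau_\kappa$, $m=m(\tau)$ and $\ell=\ell(\tau)$. The knot $\pi_\kappa$ has a local trefoil, and its linking numbers with the other components of $L\cup\gamma$ are multiples of its winding number $4$. By Lemma~\ref{L:rigid}, now applied to $L\cup\gamma$, it is filled along its meridian. So $m(\pi_\kappa)=\pm1$, and $m=\pm4$ by~\eqref{E:values}. Also $\ell\equiv4\pmod{16}$ by~\eqref{E:test}. In particular, all the values in~\eqref{E:values} are nonzero.

Cut $E(L_t)$ along the three tori that bound the copies of $E(W^+)$ and $E(W^-)$ in $N(\tau)$. Each of the three inner pieces, namely $E(W^+)$, $E(W^-)$ and $Q\cup E_J$, is the exterior of a two-component link with nonzero linking number, so its boundary is incompressible. The outer piece is the exterior of a link having the twisted image of $\tau$ as a component. This component is knotted, because the ball containing its local trefoil is disjoint from $\gamma$. Hence $\partial N(\tau)$ is incompressible in the outer piece too. By an innermost disk argument, the three tori are incompressible in $E(L_t)$.

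By Lemma~\ref{L:fibered}(c), $\phi$ is fibered on $E(W^+)$ and on $E(W^-)$. Proposition~\ref{P:sign} and~\eqref{E:values} now give $\ell m>0$ and $(\ell-2m)m<0$, that is,
\[
0<\ell/m<2 .
\]
Since $m=\pm4$ and $\ell\equiv4\pmod{16}$, the only possibility is $m=\ell=4$. Then~\eqref{E:test} gives $m(\kappa)=M_\kappa(x)$. This holds for every flexible $\kappa$, so~\eqref{E:intended} gives $\ell(\kappa)=F_\kappa(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:no}]
The slope $\mu_\gamma+t\lambda_\gamma$ bounds a disk in $E(L_t)$, so $\phi$ vanishes on it. By Claim~\ref{C:tests}, this says that $D(x)=t$.

Factoring $H_1(E(\Lambda))$ by the meridians of the nonflexible components leaves the first homology of the exterior of the flexible sublink. By~\eqref{E:generate} and~\eqref{E:rigid}, this group is generated by the slopes $r_\kappa$ of the flexible components. It is a direct sum with one summand for each unknot and each Hopf link, and each slope lies in its own summand. As in Example~\ref{X:split}, it follows that for each $j$ we can write
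\[
r_{\delta_j}=\mu_{\delta_j}+s\lambda_{\delta_j},\qquad
r_{\eta_j}=p\mu_{\eta_j}+q\lambda_{\eta_j},\qquad
r_{\eta_j'}=p'\lambda_{\eta_j'}+q'\mu_{\eta_j'},
\]
with $pq'-qp'=\pm1$. These are filling slopes, so $\phi$ is $\pm1$ on each of them. By Claim~\ref{C:tests}, we have obtained conditions (i) and (ii) of Lemma~\ref{L:multiply} for $A_j(x),B_j(x),C_j(x)$. Hence $A_j(x)B_j(x)=C_j(x)$ for every $j$, and $t\in S$.
\end{proof}

Propositions~\ref{P:yes} and~\ref{P:no} prove Theorem~\ref{T:main}, subject to Proposition~\ref{P:sign}.

\section{The links $W^+$ and $W^-$}\label{S:sign}

We use two classical criteria. By Stallings' theorem~\cite{Stallings}, a nonzero class on the exterior of a nonsplit link is fibered if and only if its kernel in the fundamental group is finitely generated. Brown's criterion~\cite[Section~4]{Brown} tests this for a group $\langle a,b\mid r\rangle$ with $r$ nontrivial and cyclically reduced; see also~\cite[Section~5]{DT}. Suppose that $\phi(a)$ and $\phi(b)$ are both nonzero, and list the values of $\phi$ on the initial subwords of $r$ of lengths $0,1,\dots,|r|-1$. Then $\ker\phi$ is finitely generated if and only if this list attains its maximum exactly once and its minimum exactly once.

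\begin{proof}[Proof of Proposition~\ref{P:sign}]
Let $W$ be the two-bridge link $\mathfrak b(12,5)$. Its two components are unknots. Its group has the standard two-bridge presentation~\cite[Chapter~12]{BZ}
\[
\langle a,b\mid awa^{-1}w^{-1}\rangle,\qquad
w=b^{\varepsilon_1}a^{\varepsilon_2}b^{\varepsilon_3}\cdots b^{\varepsilon_{11}},\qquad
\varepsilon_i=(-1)^{\lfloor5i/12\rfloor},
\]
where $a$ and $b$ are meridians of the two components. Explicitly,
\[
w=b\,a\,b^{-1}a^{-1}\,b\,a\,b\,a^{-1}b^{-1}\,a\,b .
\]
Up to sign, the linking number is the exponent sum of $b$ in $w$, which is $2$.

The exponent sums of $a$ and $b$ in the $24$ initial subwords of the relator are
\[
\begin{array}{cccccccccccc}
(0,0)&(1,0)&(1,1)&(2,1)&(2,0)&(1,0)&(1,1)&(2,1)&(2,2)&(1,2)&(1,1)&(2,1)\\
(2,2)&(1,2)&(1,1)&(0,1)&(0,2)&(1,2)&(1,1)&(0,1)&(0,0)&(1,0)&(1,1)&(0,1).
\end{array}
\]
All lie in the square $[0,2]^2$. The corners $(2,0)$ and $(0,2)$ occur once each, while $(0,0)$ and $(2,2)$ occur twice each. If $\phi(a)\phi(b)<0$, the extreme values are attained at the first two corners, so $\phi$ is fibered. If $\phi(a)\phi(b)>0$, they are attained at the other two, so $\phi$ is not fibered.

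The mirror image of $W$ has the same presentation. Orient both links so that $a$ and $b$ are positive meridians. One of them then has linking number $2$, and we take it as $W^-$. The other has linking number $-2$, and reversing one of its components gives $W^+$.
\end{proof}

\section{Proof of Corollary~\ref{C:main}}\label{S:corollary}

Fix a recursively enumerable set $S$ that is not recursive, let $L\cup\gamma$ be given by Theorem~\ref{T:main}, and let $k$ be the number of components of $L$. Fix a diagram in which $\gamma$ encircles a family of parallel strands. Given $t$, inserting full twists in these strands produces a diagram of $L_t$, from which a triangulation of $E(L_t)$ can be computed~\cite{HLP}. This manifold has $k$ boundary tori, embeds in $\R^3$ and fibers over the circle. An algorithm for \textsc{Fibered Link Exterior} on such manifolds would therefore decide membership in $S$.

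Now suppose that there were a computable bound as in the second assertion. Given $t$, we could list all link diagrams up to the resulting number of crossings, select those of fibered links~\cite{TW}, and compare their exteriors with $E(L_t)$. The manifolds being compared fiber over the circle and have nonempty boundary. They are thus solid tori or Haken manifolds with incompressible boundary, and their homeomorphism problem is decidable~\cite{Matveev}. This would again decide membership in $S$, a contradiction.\qed

\end{document}
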